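\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A counterexample to Almgren monotonicity\\ for $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $d\geq4$ and $p\neq2$ near $2$, we construct an entire $p$-harmonic function in $\R^d$ whose order of vanishing at the origin is strictly larger than its order of growth at infinity. Hence Hadamard's three spheres inequality fails with every constant, and the $p$-Laplacian has no monotone frequency of Almgren type. In high dimensions we also construct a critical point at which no blow-up is homogeneous. Both proofs follow the leading spherical harmonic of a solution across all scales. To first order in $p-2$ it obeys an ordinary differential equation, which is not a gradient flow.
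\end{abstract}

\section{Introduction}

If $u\not\equiv0$ is harmonic and $H(r)=\fint_{\partial B_r}u^2\,dS$, then $\log H$ is a convex function of $\log r$. Equivalently, Almgren's frequency \cite{Alm}
\[
N(r)=\frac{rH'(r)}{2H(r)}=\frac{r\int_{B_r}|\nabla u|^2\,dx}{\int_{\partial B_r}u^2\,dS}
\]
is nondecreasing. It is constant only when $u$ is homogeneous. The formula has two basic consequences.
\begin{enumerate}
\item[(A)] An entire solution cannot vanish at a point to a higher order than it grows at infinity.
\item[(B)] Every blow-up of a solution at a point is homogeneous.
\end{enumerate}
Formulas of this type are the standard route to unique continuation and to the structure of critical points; see \cite{GL}.

A function is $p$-harmonic, $1<p<\infty$, if it is a continuous weak solution of
\[
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0.
\]
Such a function is $C^{1,\gamma}$, and it is smooth wherever $\nabla u\neq0$. In the plane the critical points are well understood. They are isolated \cite{BI}, and near each of them $u$ has a homogeneous leading term \cite{IM,Aro}. This description underlies the proofs of the pointwise asymptotic mean value property in the plane \cite{LM,AL}. Recently Zhang \cite{Zha} obtained an Almgren-type formula for $d=2$.

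Much less is known for $d\geq3$. Unique continuation is open, except under symmetry assumptions \cite{Mer}. Granlund and Marola \cite{GM} showed that it would follow from a bound on a suitable frequency, and the higher dimensional part of \cite{Zha} assumes that a homogeneous tangent exists. Arroyo, Calder and Parviainen \cite{ACP} recently used a homogeneous solution, obtained by perturbation from $p=2$, to disprove the pointwise mean value property for $d\geq3$. Further homogeneous examples are due to Kauranen and Siltakoski \cite{KS}. To our knowledge, it has remained open whether the $p$-Laplacian has a monotone frequency, and whether (A) and (B) hold. We show that both can fail, beginning with (A).

\begin{theorem}\label{thm:main}
Let $d\geq4$. There exist $\delta,c>0$ such that for every $p$ with $0<|p-2|<\delta$ there are $\lambda>2$ and a nonconstant $p$-harmonic function $u:\R^d\to\R$ satisfying
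\begin{equation}\label{eq:main}
|u(x)|\leq\min\big\{|x|^{\lambda+c|p-2|},\ |x|^{\lambda-c|p-2|}\big\}\quad\text{for all }x\in\R^d.
\end{equation}
\end{theorem}

The proof is in Section \ref{sec:main}. Since \eqref{eq:main} concerns only the size of $u$, it rules out a monotone frequency however the height function is chosen. Write $M(r)=\max_{\overline B_r}|u|$.

\begin{corollary}\label{cor:main}
Let $u$ be the function of Theorem \ref{thm:main}.
\begin{enumerate}
\item[(i)] There is no $C$ such that $M(1)^2\leq C\,M(R)\,M(1/R)$ for all $R>1$.
\item[(ii)] If $0<H(r)\leq Cr^\mu M(Cr)^s$ for all $r>0$, with constants $C,s>0$ and $\mu\in\R$, then $\log H$ is not a convex function of $\log r$. In particular, if $H$ is locally absolutely continuous, then $rH'/H$ is not nondecreasing.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $M(1)>0$, by the proof of Theorem \ref{thm:main}, and $M(R)M(1/R)\leq R^{-2c|p-2|}$. This gives (i). In (ii), the function $\log H(e^t)-(\mu+s\lambda)t$ tends to $-\infty$ as $t\to\pm\infty$, so it is not convex.
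\end{proof}

Part (ii) applies, for example, to $\int_{\partial B_r}|u|^s\,dS$, $\int_{B_r}|\nabla u|^p\,dx$ and $\int_{\partial B_r}|\nabla u|^p\,dS$. In Section \ref{sec:blow} we use the same method to disprove (B).

\begin{theorem}\label{thm:blow}
There is $d_0$ such that the following holds for every $d\geq d_0$. There exists $\delta>0$ such that for $0<|p-2|<\delta$ there is a $p$-harmonic function $u$ in $B_1\subset\R^d$, with $u(0)=0$ and $\nabla u(0)=0$, whose rescalings $u(r\,\cdot)/M(r)$ are precompact in $C^1_{loc}(\R^d)$ as $r\to0$, do not converge, and have no homogeneous limit.
\end{theorem}

Our functions vanish to finite order, so they do not disprove unique continuation. They show that it cannot be proved for all $p$ and $d$ through a monotone frequency. We leave open the case $d=3$ and exponents far from $2$. The critical points constructed here have order larger than $2$, so they do not settle the mean value questions left in \cite{ACP}.

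\subsection{Ideas of the proofs}

Put $q=p-2$ and write the equation as $\Delta u=-q\,\Delta_\infty^Nu$, where $\Delta^N_\infty u=\nabla u\cdot D^2u\nabla u/|\nabla u|^2$. Suppose that at each scale $r$ the solution is close to a homogeneous harmonic polynomial $a(r)$ of degree $\ell$. Projecting the equation onto such polynomials gives, formally,
\begin{equation}\label{eq:formal}
(2\ell+d-2)\,\frac{da}{d\log r}=-q\,\Pi\big(\Delta_\infty^Na\big)+o(q).
\end{equation}
Invariant rays of \eqref{eq:formal} correspond to homogeneous solutions. On such a ray, with $\ell=2$, equation \eqref{eq:formal} is the formula of \cite{ACP} for the derivative of the degree at $p=2$. Related first order results for $\ell=2$ appear in \cite{KS,LL}. We take the idea of perturbing from $p=2$ inside a symmetry class from \cite{ACP}, but we study the orbits of \eqref{eq:formal} that are \emph{not} rays.

If the right hand side of \eqref{eq:formal} were a gradient, the growth rate of $a$ would be monotone along every orbit, which is Almgren's theorem to first order in $q$. It is not a gradient, and this can be seen in symmetry classes where $a$ has only two components.

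For Theorem \ref{thm:main} the components are $\Re(z_1^nz_2)$ and $\Re(z_1z_2^n)$ on $\C^2=\R^4$. Suppose $q>0$. Near the first mode, a small amount of the second mode vanishes to lower order, so its share grows as $r$ decreases. However, its presence \emph{raises} the order of vanishing of the whole solution. For $q<0$ the same orbit is traversed in the opposite direction, with the same conclusion. For Theorem \ref{thm:blow} we choose a class without mirror symmetry, in which $a(r)$ is forced to rotate forever.

Passing from one mode to another is the mechanism of Pli\'s's counterexample to unique continuation \cite{Pli}, and non-unique tangents are known for harmonic maps \cite{Whi}. In those constructions the coefficients or the target are designed for the purpose. Here the equation is fixed.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Throughout, $q=p-2$. We write $\langle f,g\rangle=\fint_{\S^{d-1}}fg\,dS$, and $\|f\|$ for the corresponding norm. We use two classical facts.
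\begin{enumerate}
\item[(F1)] The Dirichlet problem in a ball with continuous data has a unique $p$-harmonic solution, and the comparison principle holds \cite{HKM}.
\item[(F2)] A $p$-harmonic function in $B_1$ satisfies $\|u\|_{C^{1,\gamma}(B_{1/2})}\leq C\|u\|_{L^\infty(B_1)}$, where $\gamma,C>0$ can be taken to depend only on $d$ for $\frac32\leq p\leq3$ \cite{DiB,Tol}.
\end{enumerate}
By (F2), a bounded sequence of $p_j$-harmonic functions with $p_j\to2$ has a subsequence converging in $C^1_{loc}$ to a harmonic function. If the boundary values on $\partial B_1$ converge uniformly, then the convergence is uniform on $\overline B_1$. Indeed, for $x_0\in\partial B_1$ and a large fixed $k$, the function $1-|x-2x_0|^{-k}$ is a barrier at $x_0$ for all $\frac32\leq p\leq3$.

\subsection{Admissible functions}

Let $G$ be a subgroup of $O(d)$ and $\chi:G\to\{\pm1\}$ a homomorphism. A function $u$ is \emph{admissible} if $u(gx)=\chi(g)u(x)$ for all $g\in G$. Suppose that the least degree of a nonzero admissible polynomial is $\ell\geq2$, and let $E$ be the space of admissible homogeneous polynomials of degree $\ell$. They are harmonic, since $\Delta$ preserves admissibility and lowers the degree. Let $\Pi$ be the orthogonal projection of $L^2(\S^{d-1})$ onto $E$. For a continuous function $u$ set
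\[
a(r)=r^{-\ell}\,\Pi\big[u(r\,\cdot)\big]\in E.
\]
By uniqueness, a $p$-harmonic function with boundary values in $E$ is admissible. We first show that it stays close to $E$ at every scale, by a compactness iteration in the manner of Caffarelli \cite{Caf}.

\begin{lemma}\label{lem:close}
For every $\eta>0$ there is $\delta>0$ with the following property. If $|q|<\delta$ and $u$ is $p$-harmonic in $B_R$ with boundary values in $E\setminus\{0\}$, then for all $0<r\leq R/2$ we have $a(r)\neq0$ and
\begin{equation}\label{eq:close}
\big\|r^{-\ell}u(r\,\cdot)-a(r)\big\|_{C^1(\overline B_1)}\leq\eta\,\|a(r)\|.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $R=1$. Call $v$ \emph{$\sigma$-close} if $\|v-Y\|_{L^\infty(B_1)}\leq\sigma\|Y\|$ for some $Y\in E\setminus\{0\}$. Given $\sigma>0$, the function $u$ is $\sigma$-close if $\delta$ is small, by the uniform convergence noted above.

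Let $v$ be admissible, $p$-harmonic in $B_1$ and $\sigma$-close, normalized so that $\|Y\|=1$. Let $\theta\in(0,\frac12)$. By compactness, if $\delta=\delta(\sigma,\theta)$ is small, there are an admissible harmonic function $h$ and a unit vector $\widehat Y\in E$ with
\[
\|h-\widehat Y\|_{L^\infty(B_1)}\leq\sigma\quad\text{and}\quad\|v-h\|_{C^1(\overline B_{1/2})}\leq\sigma(\theta/2)^{\ell+1}.
\]
The homogeneous terms of the Taylor series of $h$ at $0$ are admissible, so those of degree less than $\ell$ vanish. Let $Z\in E$ be the term of degree $\ell$. Interior estimates for $h-\widehat Y$ give $C_0=C_0(d,\ell)\geq1$ such that $\|Z-\widehat Y\|\leq C_0\sigma$ and $\|r^{-\ell}h(r\,\cdot)-Z\|_{C^1(\overline B_1)}\leq C_0\sigma r$ for $r\leq\frac12$. Hence
\begin{equation}\label{eq:step}
\big\|r^{-\ell}v(r\,\cdot)-Z\big\|_{C^1(\overline B_1)}\leq(C_0+1)\sigma r\quad\text{for }\theta/2\leq r\leq1/2.
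\end{equation}

Fix $\theta=1/(2C_0+2)$ and let $\sigma\leq1/(2C_0)$, so that $\|Z\|\geq\frac12$. Then \eqref{eq:step} with $r=\theta$ shows that $v(\theta\,\cdot)$ is again $\sigma$-close. By induction, \eqref{eq:step} applies to a multiple of $u(\theta^j\,\cdot)$ for every $j\geq0$. The intervals $[\theta^{j+1}/2,\theta^j/2]$ cover $(0,\frac12]$, and $\Pi Z=Z$. So \eqref{eq:close} holds with $C\sigma$ in place of $\eta$, and it remains to take $\sigma$ small.
\end{proof}

\subsection{The equation for $a(r)$}

Put $\kappa=2\ell+d-2$. By Green's formula,
\begin{equation}\label{eq:green}
\fint_{\S^{d-1}}\nabla Y\cdot\nabla Z\,dS=\ell\kappa\,\langle Y,Z\rangle\quad\text{for }Y,Z\in E.
\end{equation}
Define $\F:E\to E$ by
\begin{equation}\label{eq:F}
\langle\F(Y),Z\rangle=\fint_{\S^{d-1}}\big(\nabla Y\cdot\nabla Z-\ell\kappa\,YZ\big)\log|\nabla Y|\,dS\quad\text{for }Z\in E.
\end{equation}
Since $\ell Y=x\cdot\nabla Y$, the integrand is a continuous function of $x$, $\nabla Y$ and $Z$. Thus $\F$ is continuous. By \eqref{eq:green}, $\F(tY)=t\F(Y)$ for all $t\in\R$. Also, $\F$ commutes with every orthogonal change of variables that preserves $E$. The next result is the rigorous form of \eqref{eq:formal}.

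\begin{proposition}\label{prop:ode}
For every $\eta>0$ there is $\delta>0$ such that, for $0<|q|<\delta$ and $u$ as in Lemma \ref{lem:close},
\begin{equation}\label{eq:ode}
\frac{da}{d\log r}=\frac q\kappa\Big(\F(a)-\ell(\ell-1)a+\mathcal E\Big),\qquad\|\mathcal E(r)\|\leq\eta\|a(r)\|,
\end{equation}
for all $0<r\leq R/2$.
\end{proposition}

\begin{proof}
After scaling $x$ and $u$ we may assume $r=1$ and $\|a(1)\|=1$. Write $Y=a(1)$, and let $Z\in E$ with $\|Z\|=1$. Then
\[
\langle a'(1),Z\rangle=\fint_{\S^{d-1}}(\partial_ru-\ell u)Z\,dS.
\]
Since $Z$ is harmonic and $|\nabla u|^q\nabla u$ is continuous and divergence free,
\[
\int_{B_1}\nabla u\cdot\nabla Z\,dx=\ell\int_{\S^{d-1}}uZ\,dS,\qquad
\int_{B_1}|\nabla u|^q\nabla u\cdot\nabla Z\,dx=\int_{\S^{d-1}}|\nabla u|^q\,\partial_ru\,Z\,dS.
\]
With $\Psi_q(\xi)=(|\xi|^q-1)\xi/q$, subtracting these identities gives
\[
\frac1q\int_{\S^{d-1}}(\partial_ru-\ell u)Z\,dS=\int_{B_1}\Psi_q(\nabla u)\cdot\nabla Z\,dx-\int_{\S^{d-1}}\big(\Psi_q(\nabla u)\cdot x\big)Z\,dS.
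\]
As $q\to0$, we have $\Psi_q(\xi)\to\xi\log|\xi|$ uniformly on bounded sets. By Lemma \ref{lem:close}, the right hand side is therefore
\[
\int_{B_1}\nabla Y\cdot\nabla Z\,\log|\nabla Y|\,dx-\ell\int_{\S^{d-1}}YZ\log|\nabla Y|\,dS+o(1),
\]
where $o(1)$ is uniform in $u$, $r$ and $Z$. In polar coordinates, the first integral divided by $|\S^{d-1}|$ equals
\[
\frac1\kappa\fint_{\S^{d-1}}\nabla Y\cdot\nabla Z\,\log|\nabla Y|\,dS-\frac{\ell-1}{\kappa^2}\fint_{\S^{d-1}}\nabla Y\cdot\nabla Z\,dS.
\]
Now \eqref{eq:ode} follows from \eqref{eq:green} and \eqref{eq:F}.
\end{proof}

\subsection{A class with two modes in $\R^4$}\label{sec:two}

Identify $\R^4$ with $\C^2$. For an integer $n\geq3$ let
\[
P_0=z_1^nz_2,\qquad P_1=z_1z_2^n,\qquad Y_j=\Re P_j.
\]
Let $G$ be generated by complex conjugation, with $\chi=1$, and by the diagonal unitary maps that multiply $P_0$ and $P_1$ by a common sign, with $\chi$ equal to that sign.

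\begin{lemma}\label{lem:class}
For this group, $\ell=n+1$ and $E=\operatorname{span}\{Y_0,Y_1\}$.
\end{lemma}

\begin{proof}
The weight of the monomial $z_1^{i}\bar z_1^{i'}z_2^{j}\bar z_2^{j'}$ is $(\mu_1,\mu_2)=(i-i',j-j')$. By duality for subgroups of the torus, every monomial of an admissible polynomial has weight $c_0(n,1)+c_1(1,n)$, with integers $c_0,c_1$ whose sum is odd. Its degree is at least
\[
|\mu_1|+|\mu_2|\geq|\mu_1+\mu_2|=|c_0+c_1|(n+1)\geq n+1.
\]
Equality requires $c_0+c_1=\pm1$ and $\mu_1\mu_2\geq0$. Since $n\geq3$, this leaves only $P_0$, $P_1$ and their conjugates. Invariance under conjugation makes the coefficients real.
\end{proof}

The polynomials $Y_0$ and $Y_1$ are orthogonal and have the same norm. Two further isometries preserve $E$. The swap $z_1\leftrightarrow z_2$ exchanges $Y_0$ and $Y_1$, and there is a diagonal unitary map that fixes $P_0$ and changes the sign of $P_1$. Hence
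\[
\Phi(\rho)=\frac{\langle\F(Y_0+\rho Y_1),Y_0\rangle}{\|Y_0\|^2}
\]
is an even continuous function on $\R$. If $a=a_0Y_0+a_1Y_1$, then the coefficient of $Y_j$ in $\F(a)$ is
\begin{equation}\label{eq:coef}
a_j\,\Phi(a_{1-j}/a_j)\quad\text{whenever }a_j\neq0.
\end{equation}
The following two properties drive the construction. They are verified in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:Phi}
If $n$ is large enough, then
\begin{enumerate}
\item[(i)] $\Phi(\rho)>\Phi(0)$ for all $0<\rho\leq1$;
\item[(ii)] the limit $\Phi(\infty)=\lim_{\rho\to\infty}\Phi(\rho)$ exists, and $\Phi(\infty)<\Phi(0)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

It suffices to treat $d=4$. Adding variables on which $u$ does not depend preserves both the equation and \eqref{eq:main}. Fix $n$ as in Lemma \ref{lem:Phi}.

\medskip\noindent\emph{Step 1: Choice of constants.}
By (ii) there are $\rho_2\in(0,1)$ and $c_0>0$ such that $\Phi(\rho)-\Phi(1/\rho)\geq2c_0$ for $0<\rho\leq\rho_2$. By (i) and continuity there is $\rho_1\in(0,\rho_2)$ such that
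\[
\Phi_1:=\max_{[0,\rho_1]}\Phi<\min_{[\rho_2,1]}\Phi=:\Phi_2.
\]
Set
\[
c_1=\frac{\Phi_2-\Phi_1}4,\qquad\Phi_*=\frac{\Phi_1+\Phi_2}2,\qquad\lambda=\ell+\frac q\kappa\big(\Phi_*-\ell(\ell-1)\big).
\]
For a solution as in Lemma \ref{lem:close}, write $a=a_0Y_0+a_1Y_1$ and define
\[
b=\max\{|a_0|,|a_1|\},\qquad\rho=\frac{\min\{|a_0|,|a_1|\}}{b}\in[0,1],\qquad\tau=-\frac q\kappa\log r.
\]
We take $\eta$ small in Proposition \ref{prop:ode}, depending only on $n$, $\rho_1$, $c_0$ and $c_1$, and let $0<|q|<\delta$. Then \eqref{eq:ode} and \eqref{eq:coef} give
\begin{equation}\label{eq:rho}
\frac{d\log\rho}{d\tau}\geq\Phi(\rho)-\Phi(1/\rho)-c_0\geq c_0\quad\text{whenever }\rho_1\leq\rho\leq\rho_2,
\end{equation}
and, for almost every $\tau$,
\begin{equation}\label{eq:b}
\Big|\frac d{d\tau}\log\big(r^{\ell-\lambda}b\big)+\Phi(\rho)-\Phi_*\Big|\leq c_1.
\end{equation}

\medskip\noindent\emph{Step 2: Solutions in large balls.}
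Let $R\geq2$. For $0\leq s\leq1$, consider the $p$-harmonic function in $B_R$ with boundary values $Y_0+sY_1$. By the comparison principle it depends continuously on $s$, and $a(1)\neq0$ by Lemma \ref{lem:close}. So the value of $\rho$ at $r=1$ is continuous in $s$.

By uniqueness and the two isometries of Section \ref{sec:two}, we have $a_1\equiv0$ when $s=0$ and $a_0\equiv a_1$ when $s=1$. We can therefore choose $s$ so that $\rho=\rho_1$ at $r=1$. Let $u_R$ be the corresponding solution, multiplied by a constant so that $b=1$ at $r=1$.

\medskip\noindent\emph{Step 3: Decay in both directions.}
We have $\rho=\rho_1$ at $\tau=0$. By \eqref{eq:rho}, it follows that
\[
\rho\leq\rho_1\ \text{ for }\tau\leq0,\qquad\rho\geq\rho_2\ \text{ for }\tau\geq\tau_0:=\frac1{c_0}\log\frac{\rho_2}{\rho_1},
\]
as long as $r\leq R/2$. By \eqref{eq:b}, the derivative of $\log(r^{\ell-\lambda}b)$ with respect to $\tau$ is then at least $c_1$ for $\tau\leq0$, at most $-c_1$ for $\tau\geq\tau_0$, and bounded in between. Hence $r^{\ell-\lambda}b\leq Ce^{-c_1|\tau|}$. Together with \eqref{eq:close}, this gives
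\[
\max_{\overline B_r}|u_R|\leq C\,r^\lambda\exp\Big(-\frac{c_1}\kappa\,|q|\,|\log r|\Big)\quad\text{for }0<r\leq R/2,
\]
with $C$ independent of $R$.

By (F2), along a sequence $R\to\infty$ the functions $u_R$ converge in $C^1_{loc}(\R^4)$ to a $p$-harmonic function $u$ that satisfies the same bound for all $r>0$. We have $u(0)=0$, and $b=1$ at $r=1$, so $u$ is not constant in $B_1$. Dividing $u$ by $C$ gives \eqref{eq:main} with $c=c_1/\kappa$. Finally, $\lambda>2$ if $\delta$ is small, because $\ell\geq4$. \qed

\section{A critical point with no homogeneous blow-up}\label{sec:blow}

We now construct a class in which $E$ is a plane and $\F$ has no eigenvector.

\subsection{The symmetry class}

On $\C^7$ use coordinates $z$, $\zeta_j$, $w_j$, with $j\in\mathbb Z/3\mathbb Z$. Let $\omega=e^{2\pi i/3}$. For an integer $D\geq2$ put
\[
m_j=\zeta_j^D\,w_j\,w_{j+1}^2,\qquad V=\sum_j\omega^j\Re m_j,\qquad y_\theta=\Re(e^{i\theta}zV).
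\]
Each $y_\theta$ is a harmonic polynomial, and it is invariant under the following maps:
\begin{enumerate}
\item[(a)] the diagonal unitary maps that multiply $z,m_0,m_1,m_2$ by a common sign;
\item[(b)] conjugation of all the $\zeta_j$ and $w_j$;
\item[(c)] the substitution $(z,\zeta_j,w_j)\mapsto(\omega z,\zeta_{j+1},w_{j+1})$.
\end{enumerate}
Take $K$ copies of $\C^7$, so that $d=14K$, and set
\[
Y_\theta(x^1,\dots,x^K)=\sum_{k=1}^Ky_\theta(x^k).
\]
Let $G$ be generated by the maps (a)--(c) acting on single copies, the permutations of the copies, and the map that changes the sign of $z$ in all copies at once. Each element of $G$ multiplies $Y_\theta$ by a sign, which defines $\chi$.

\begin{lemma}\label{lem:class2}
For this group, $\ell=D+4$ and $E=\{tY_\theta: t\geq0,\ \theta\in\R\}$.
\end{lemma}

\begin{proof}
A monomial of an admissible polynomial has odd degree in $(z,\bar z)$ in at least one copy. By (a), its weight in the variables $(\zeta,w)$ of that copy is $\sum_jc_j\operatorname{weight}(m_j)$, with integers $c_j$ whose sum is odd. If $\sum_j|c_j|\geq3$, its degree is at least $3D+1>D+4$. Otherwise its degree is at least $D+4$, with equality only when it is the product of $z$ or $\bar z$ with some $m_j$ or $\bar m_j$. By (b), only $\Re m_j$ occurs. By (c), only $zV$ and its conjugate occur. The permutations force the same coefficient in every copy.
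\end{proof}

Write $Y_\theta'=\partial_\theta Y_\theta=Y_{\theta+\pi/2}$. The $Y_\theta$ are obtained from one another by rotating the variables $z$. Hence $\langle Y_\theta,Y'_\theta\rangle=0$, and the number
\[
\Omega=\frac{\langle\F(Y_\theta),Y_\theta'\rangle}{\|Y_\theta'\|^2}
\]
does not depend on $\theta$.

Below, $\E$ denotes expectation when all real coordinates are independent standard Gaussians. We write $y=y_0$, $y'=y_{\pi/2}$ and $\Gamma=|\nabla y|^2$. The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:moment}
If $D$ is large enough, then $\E[yy'\,\Gamma^2]\neq0$.
\end{lemma}

\begin{proposition}\label{prop:rot}
Fix $D$ as in Lemma \ref{lem:moment}. If $K$ is large enough, then $\Omega\neq0$.
\end{proposition}

\begin{proof}
The function $\nabla Y_\theta\cdot\nabla Y_\theta'\log|\nabla Y_\theta|$ is the $\theta$-derivative of a function of $|\nabla Y_\theta|$. Its integral over the sphere therefore vanishes. By \eqref{eq:F}, $\Omega$ is a nonzero multiple of $\fint Y_0Y_0'\log|\nabla Y_0|\,dS$. Using homogeneity and $\langle Y_0,Y_0'\rangle=0$, it is also a nonzero multiple of $\E[Y_0Y_0'\log|\nabla Y_0|^2]$.

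Changing the sign of $z$ in one copy preserves $|\nabla Y_0|$. So the products $y(x^k)y'(x^l)$ with $k\neq l$ do not contribute. Since $\E[yy']=0$,
\[
\E\big[Y_0Y_0'\log|\nabla Y_0|^2\big]=K\,\E\big[yy'\log(1+\Gamma/S)\big],
\]
where $S$ is independent of $(y,y',\Gamma)$ and is a sum of $K-1$ independent copies of $\Gamma$.

The operator $L=\Delta-x\cdot\nabla$ is symmetric for the Gaussian measure, and $|\nabla y_\theta|^2=(\ell+L/2)y_\theta^2$. Therefore
\[
\E[yy'\,\Gamma]=\tfrac14\,\partial_\theta\big|_{\theta=0}\,\E\big[y_\theta^2\,|\nabla y_\theta|^2\big]=0.
\]
Using $|\log(1+t)-t+t^2/2|\leq t^3/3$ for $t\geq0$, we obtain
\begin{equation}\label{eq:expand}
\E\big[yy'\log(1+\Gamma/S)\big]=-\tfrac12\,\E[S^{-2}]\;\E[yy'\,\Gamma^2]+O\big(\E[S^{-3}]\big).
\end{equation}

By Jensen's inequality, $\E[S^{-2}]\geq(K\,\E\Gamma)^{-2}$. Since $\Gamma$ is a nonzero nonnegative polynomial, $\E[\Gamma^{-\varepsilon}]<\infty$ for some $\varepsilon>0$. For $K-1\geq3/\varepsilon$, the arithmetic--geometric mean inequality and Jensen's inequality give
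\[
(K-1)^3\,\E[S^{-3}]\leq\big(\E[\Gamma^{-3/(K-1)}]\big)^{K-1}\leq\big(\E[\Gamma^{-\varepsilon}]\big)^{3/\varepsilon}.
\]
Thus the first term on the right of \eqref{eq:expand} dominates when $K$ is large, and it is nonzero by Lemma \ref{lem:moment}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:blow}}

Fix $D$ and $K$ as in Proposition \ref{prop:rot}, and put $d_0=14K$. As before, it suffices to treat $d=d_0$. Let $u$ be the $p$-harmonic function in $B_1$ with boundary values $Y_0$. By Lemmas \ref{lem:close} and \ref{lem:class2}, we can write $a(r)=b(r)Y_{\theta(r)}$ for $r\leq\frac12$, with $C^1$ functions $b>0$ and $\theta$. If $\delta$ is small, Proposition \ref{prop:ode} gives
\begin{equation}\label{eq:theta}
\Big|\frac{d\log b}{d\log r}\Big|\leq1,\qquad\frac{|q\Omega|}{2\kappa}\leq\Big|\frac{d\theta}{d\log r}\Big|\leq\frac{2|q\Omega|}{\kappa}.
\end{equation}

By \eqref{eq:close}, $M(r)$ is comparable to $r^\ell b(r)$. Hence $M(r)\leq Cr^{\ell-1}$, so $u(0)=0$ and $\nabla u(0)=0$. Also $M(sr)\leq Cs^{\ell+1}M(r)$ for $1\leq s\leq1/(2r)$. By (F2), the rescalings $u(r\,\cdot)/M(r)$ are precompact in $C^1_{loc}(\R^d)$. They do not converge, since $\theta(r)$ is continuous and unbounded as $r\to0$.

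Let $v$ be a limit along a sequence $r_j\to0$. For $s>0$, the projection $\Pi[v(s\,\cdot)]$ is nonzero, and it is the limit of positive multiples of $Y_{\theta(sr_j)}$. By \eqref{eq:theta}, its direction in $E$ is not constant in $s$. If $v$ were homogeneous, the direction would be constant. \qed

\appendix
\section{Explicit computations}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:Phi}]
Here $\ell=n+1$ and $\ell\kappa=2\Lambda$, where $\Lambda=(n+1)(n+2)$. On $\S^3$ the variable $s=|z_1|^2$ is uniformly distributed in $[0,1]$. The angle $\varphi=\arg(\bar z_1z_2)^{n-1}$ is uniformly distributed and independent of $s$. Put
\[
t=1-s,\qquad A=n^2t+s,\qquad B=n^2s+t.
\]

\medskip\noindent\emph{Step 1: Formulas for $\Phi$.}
Let $\partial$ denote the holomorphic gradient. For holomorphic $P$ and $Q$ we have $\nabla\Re P\cdot\nabla\Re Q=\Re(\partial P\cdot\overline{\partial Q})$. If both are homogeneous of degree $\ell$, averaging \eqref{eq:F} over $z\mapsto e^{i\alpha}z$ gives
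\begin{equation}\label{eq:holo}
\langle\F(\Re P),\Re Q\rangle=\frac12\fint_{\S^3}\Re\big(\partial P\cdot\overline{\partial Q}-\Lambda P\overline Q\big)\log|\partial P|^2\,dS.
\end{equation}
Moreover $\|Y_j\|^2=1/(2\Lambda)$, and on $\S^3$
\[
|\partial P_0|^2=s^{n-1}A,\qquad|\partial P_1|^2=t^{n-1}B,\qquad
\partial P_1\cdot\overline{\partial P_0}=n(\bar z_1z_2)^{n-1},\qquad P_1\overline{P_0}=st(\bar z_1z_2)^{n-1}.
\]
Let $P=P_0+\rho P_1$ with $\rho>0$, and put $X=\rho\,(t/s)^{(n-1)/2}$. Then
\[
|\partial P|^2=s^{n-1}A\Big(1+\frac BAX^2+\frac{2nX}A\cos\varphi\Big)=s^{n-1}AT\,\Big|1+\frac{nX}{AT}e^{i\varphi}\Big|^2,
\]
where $T$ is the larger root of $T^2-(1+BX^2/A)T+n^2X^2/A^2=0$. Since $T\geq nX/A$, the averages over $\varphi$ of $\log|\partial P|^2$ and of $\cos\varphi\,\log|\partial P|^2$ are $\log(s^{n-1}AT)$ and $nX/(AT)$. Taking $Q=P_0$ and $Q=P_1$ in \eqref{eq:holo}, and recalling \eqref{eq:coef}, we find
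\begin{align}
\Phi(\rho)&=\Lambda\int_0^1\Big[s^{n-1}(A-\Lambda st)\log(s^{n-1}AT)+\rho^2t^{n-1}(n-\Lambda st)\frac n{AT}\Big]ds,\label{eq:Phi0}\\
\Phi(1/\rho)&=\Lambda\int_0^1\Big[t^{n-1}(B-\Lambda st)\log(s^{n-1}AT)+t^{n-1}(n-\Lambda st)\frac n{AT}\Big]ds.\label{eq:Phi1}
\end{align}

Note that $AB-n^2=(n^2-1)^2st\geq0$. The quadratic defining $T$ is therefore nonpositive at $1$, so $T\geq1$. From $T-1=BX^2/A-n^2X^2/(A^2T)$ and $\log T\geq(T-1)/T$ we get
\begin{equation}\label{eq:T}
1\leq T\leq1+\frac BAX^2,\qquad\log T\geq\frac{(n^2-1)^2st}{A^2}\,\frac{X^2}T.
\end{equation}

\medskip\noindent\emph{Step 2: Proof of \textup{(i)}.}
Let $0<\rho\leq1$. By \eqref{eq:Phi0}, $\Phi(\rho)-\Phi(0)=\Lambda\int_0^1I\,ds$, where
\[
I=s^{n-1}(A-\Lambda st)\log T+\rho^2t^{n-1}(n-\Lambda st)\frac n{AT}.
\]
Suppose $t\geq\frac14$ and $n$ is large. Then $n^2/4\leq A\leq n^2$, and
\[
A-\Lambda st=n^2t^2+s^2-(3n+1)st\geq n^2/20.
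\]
Since $s^{n-1}X^2=\rho^2t^{n-1}$, it follows from \eqref{eq:T} that
\[
I\geq\frac{\rho^2t^{n-1}st}T\Big(\frac{(n^2-1)^2}{20n^2}-\frac{4\Lambda}n\Big)\geq\frac{\rho^2t^{n-1}st}T.
\]
For $\frac13\leq t\leq\frac12$ we have $X\leq1$ and $B/A\leq4$, so $T\leq5$. The integral of $I$ over $\{t\geq\frac14\}$ is thus at least $c\rho^23^{-n}$, with an absolute constant $c>0$.

For $t\leq\frac14$ we use $1\leq A,B\leq n^2$ and $0\leq\log T\leq n^2X^2$. These give $|I|\leq Cn^4\rho^24^{-n}$, with $C$ absolute. Hence $\Phi(\rho)>\Phi(0)$ for all $0<\rho\leq1$ once $n$ is large.

\medskip\noindent\emph{Step 3: Proof of \textup{(ii)}.}
As $\rho\to0$ we have $T\to1$. By \eqref{eq:T} and dominated convergence, $\Phi(\infty)$ exists and is given by \eqref{eq:Phi1} with $T=1$. Let $\mathcal Dg=\frac d{ds}\big(st\frac{dg}{ds}\big)$. Direct differentiation gives
\begin{gather*}
s^{n-1}(A-\Lambda st)=\mathcal D(s^nt),\qquad t^{n-1}(B-\Lambda st)=\mathcal D(st^n),\qquad\mathcal D\log(s^{n-1}A)=\frac{n^2}{A^2}-n,\\
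t^{n-1}(n-\Lambda st)=\frac d{ds}\Big[st^n\big((n+1)t-1\big)\Big],\qquad\frac d{ds}\frac1A=\frac{n^2-1}{A^2}.
\end{gather*}
We integrate by parts in \eqref{eq:Phi0} and \eqref{eq:Phi1}. All boundary terms vanish, and $s^nt$ and $st^n$ have the same integral. The result is
\[
\Phi(0)-\Phi(\infty)=\Lambda n\int_0^1\frac{st}{A^2}\Big[n\big(s^{n-1}-t^{n-1}\big)+(n^2-1)\,t^{n-1}\big((n+1)t-1\big)\Big]ds.
\]
The bracket is positive for $n\geq3$. If $t\geq\frac12$, this follows from $(n^2-1)(n-1)/2>n$. If $\frac1{n+1}\leq t<\frac12$, the first term is positive and the second is nonnegative. If $t<\frac1{n+1}$, then $s>nt$, so $ns^{n-1}>n^nt^{n-1}\geq(n^2+n-1)t^{n-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:moment}]
Let $W=zV$. Then $yy'=-\frac12\Im W^2$ and $\Gamma=\frac12\big(|\nabla W|^2+\Re(\nabla W\cdot\nabla W)\big)$, where the dot product is complex bilinear. Moreover
\[
|\nabla W|^2=2|V|^2+|z|^2|\nabla V|^2,\qquad\nabla W\cdot\nabla W=z^2\,\nabla V\cdot\nabla V.
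\]
A complex coordinate satisfies $\E|z|^{2k}=2^kk!$. Taking the expectation in $z$ gives $\E[yy'\,\Gamma^2]=-2J$, where
\[
J=\Im\E\Big[\big(|V|^2+3|\nabla V|^2\big)\,V^2\;\overline{\nabla V\cdot\nabla V}\Big].
\]

We expand $J$ multilinearly in the functions $v_j=\Re m_j$, using
\[
|\nabla v_j|^2=|m_j|^2\Big(\frac{D^2}{|\zeta_j|^2}+\frac1{|w_j|^2}+\frac4{|w_{j+1}|^2}\Big),\qquad
\nabla v_j\cdot\nabla v_{j+1}=\frac{2\Re(m_j\overline m_{j+1})}{|w_{j+1}|^2}.
\]
Rotating $\zeta_j$ shows that a term has zero expectation unless each $v_j$ occurs in it an even number of times. For $i\neq j$ let $Z_{ij}=\E\big[|m_i|^4|m_j|^2\big]$. These numbers are invariant under the cyclic shift of indices, and
\[
Z_{01}=2!\,5!\,2!\;Z=480\,Z,\qquad Z_{10}=1!\,4!\,4!\;Z=576\,Z,\qquad\text{where }Z=2^{3D+9}(2D)!\,D!.
\]

There are three kinds of terms. Those containing a single $v_j$ are real and do not contribute to $J$. Those containing all three are $O\big(D^22^{3D}(D!)^3\big)=o(Z)$ as $D\to\infty$. In the remaining terms, one $v_j$ occurs four times and another occurs twice. Such a term is $O(D^kZ)$, where $k\leq2$ is the number of its factors $D^2/|\zeta_j|^2$. Keeping only the terms with $k=2$, we obtain
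\[
J=\frac32\sum_{i\neq j}\Im\big(\omega^{2(i-j)}\big)\sum_{l\in\{i,j\}}\E\Big[|m_i|^2|m_j|^2|m_l|^2\,\frac{D^4}{|\zeta_j|^2|\zeta_l|^2}\Big]+O(DZ).
\]
The last expectation equals $D^2Z_{ji}/16+O(DZ)$ when $l=j$, and $D^2Z_{ij}/8$ when $l=i$. Since $\Im\omega^{2(i-j)}$ is antisymmetric in $i$ and $j$,
\[
J=\frac{9D^2}{32}\,\sin\frac{4\pi}3\,\big(Z_{10}-Z_{01}\big)+O(DZ)=-\frac{27\sqrt3}2\,D^2Z+O(DZ).
\]
This is nonzero for large $D$.
\end{proof}

\end{document}
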